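\documentclass[11pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\Sc}{\mathcal{S}}
\newcommand{\Qbar}{\overline{\Q}}
\newcommand{\Nm}{\mathbf{N}}
\newcommand{\sQ}{\mathsf{Q}}
\newcommand{\sR}{\mathsf{R}}
\newcommand{\sU}{\mathsf{U}}
\newcommand{\sV}{\mathsf{V}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\MW}{\mathrm{MW}}

\newtheorem{mytheo}{Theorem}
\renewcommand{\themytheo}{\Alph{mytheo}}
\newtheorem{prop}{Proposition}[subsection]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{theo}[prop]{Theorem}
\theoremstyle{definition}
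\newtheorem{defi}[prop]{Definition}
\newtheorem{rem}[prop]{Remark}

\title{Congruences modulo $p$ to $y^2=x^3-p$ are trivial for $p\geq 11$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\section*{Introduction}

This paper determines exactly the primes for which the statement in its title holds.

\begin{mytheo}\label{thA}
Let $p$ be a prime and let $E/\Q$ be the elliptic curve $y^2=x^3-p$. If $p\geq 11$, then every elliptic curve $F/\Q$ with $F[p]\simeq E[p]$ as $G_{\Q}$-modules is isogenous to $E$. This fails for every $p\leq 7$.
\end{mytheo}

Two elliptic curves over a number field are \emph{congruent modulo $p$} when their $p$-torsion Galois modules are isomorphic. We call the congruence \emph{trivial} when the curves are isogenous.

The case $p=23$ of Theorem \ref{thA} is the main result of Studnia \cite{St}. His method applies to the quadratic twists of $y^2=x^3+p$ for $p\equiv 5 \bmod 9$, and of $y^2=x^3+p^2$ for $p\equiv 2\bmod 9$. For these curves it proves triviality when $11\leq p\leq 59$ \cite[Theorem E]{St}. For larger $p$ it only restricts the conductor of $F$: certain ``exceptional primes'' have to be excluded by a computation for each $p$, and the last step is a search in tables of elliptic curves. Our argument needs neither computation, and it allows arbitrary sextic and quartic twists.

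\begin{mytheo}\label{thB}
Let $p\geq 11$ be a prime and let $E/\Q$ be an elliptic curve with complex multiplication. Assume that no quadratic twist of $E$ has good reduction at $p$. Then every congruence modulo $p$ to $E$ over $\Q$ is trivial.

In particular, this holds for $y^2=x^3+n$ whenever $3\nmid v_p(n)$, and for $y^2=x^3+nx$ whenever $v_p(n)$ is odd.
\end{mytheo}

The strong form of the Frey--Mazur conjecture predicts that all congruences over $\Q$ modulo primes $p\geq 19$ are trivial (see \cite{CF} and \cite[Introduction]{St}). When $E$ has complex multiplication by $K$, the difficulty depends on the behaviour of $p$ in $K$. If $p$ is ramified or split, Theorem \ref{thB} follows quickly from work of Mazur \cite{Maz}, Bilu--Parent--Rebolledo \cite{BPR} and Balakrishnan--Dogra--M\"uller--Tuitman--Vonk \cite{B13}. If $p$ is inert, $F$ gives a rational point of $X_{ns}^+(p)$, and we are in the remaining case of Serre's uniformity question.

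The rational points of $X_{ns}^+(p)$ are known for $p=13,17$ \cite{B13,B17}; see \cite{HLLMP} for recent work on the next levels. For general $p$, Le Fourn--Lemos \cite{LFL} and Furio--Lombardo \cite{FL} have treated Galois images properly contained in the normalizer of the Cartan subgroup. Turcas \cite{Tur} deduces Serre's uniformity from the Bombieri--Lang conjecture. He also reports \cite[\S 1.4]{Tur} an announcement by Alp\"oge, not accompanied by proofs, of the bound $2^{2^{161}}$ over $\Q$. A bound of this kind would give Theorem \ref{thB} for very large $p$. The point of Theorem \ref{thB} is that it covers every $p\geq 11$, which by Theorem \ref{thA} is the whole possible range.

In the inert case we prove a stronger statement, over the field of complex multiplication.

\begin{mytheo}\label{thC}
Let $K$ be $\Q(\sqrt{-3})$ or $\Q(\sqrt{-1})$, and let $p\geq 11$ be a prime inert in $K$. Let $E/K$ be an elliptic curve with complex multiplication by $\OO_K$, no quadratic twist of which has good reduction at $p$. Then every elliptic curve $F/K$ with $F[p]\simeq E[p]$ as $G_K$-modules is isomorphic to $E$ over $K$.
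\end{mytheo}

Studnia follows Mazur's strategy, which requires a quotient of rank zero of the Jacobian of the twisted modular curve $X_E(p)$. Such quotients are scarce, since almost all factors of this Jacobian have root number $-1$. We work with factors of rank one instead.

Let $g$ be a newform of weight two on $\Gamma_1(p)$, and let $\beta$ be a character of $(\OO_K/p)^{\times}/\OO_K^{\times}$. Each of $E$ and $F$ defines an element of the $(g,\beta)$-component of the Mordell--Weil group of $J_1(p)$. The element defined by $E$ is a Heegner point. By Nekov\'a\v r's extension \cite{Nek} of Kolyvagin's theorem, the two elements are therefore linearly dependent. The component has \emph{two} $p$-adic logarithms, one for each embedding of $K$ in $\Qbar_p$, so a $2\times 2$ determinant of abelian integrals vanishes.

We study this equation at $p$ itself. There, the assumption on the reduction of $E$ forces $F$ to be $p$-adically very close to $E$. The leading term of the equation is a product of two Taylor coefficients, at $j=0$ or $j=1728$, of a level one eigenform modulo $p$. It remains to show that these products do not all vanish. Let $\lambda_{a,b}$ be the linear form sending a normalized eigenform to the product of its $a$-th and $b$-th Taylor coefficients (Definition \ref{def-lambda}), and let $2e$ be the number of units of $\OO_K$.

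\begin{mytheo}\label{thD}
Let $p\geq 23$ be inert in $K$. Then $\lambda_{1,e+1}$ is non-zero on $S_{p-1-2e}(\F_p)$, or $\lambda_{1,3e+1}$ is non-zero on $S_{p-1-4e}(\F_p)$.
\end{mytheo}

To prove this, we express both linear forms in terms of $\lambda_{0,e}$ in another weight. That form involves the value at a supersingular point, and can be tested explicitly. The primes $11$, $17$ and $19$ are treated with the form $\Delta$. All the calculations can be done by hand.

The general framework is the method of Chabauty and Coleman \cite{Col}, used with all the embeddings of a number field as in Siksek's work \cite{Sik}. Factors of rank one given by Kolyvagin's theorem were used for $X_{ns}^+(p)$ by Dogra and Le Fourn \cite{DLF}, to prove the finiteness of a quadratic Chabauty set. Our coordinate near the supersingular point is of the kind used by Gross and Hopkins \cite{GH}.

Let us record what this paper does not prove.

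\begin{enumerate}[itemsep=4pt]
\item \emph{Good reduction at $p$:} One would like Theorem \ref{thB} for all curves with complex multiplication and all $p\geq 19$. We fall short of this. The determinant still vanishes when $E$ has good reduction at an inert $p$, but $F$ may then lie in other supersingular residue discs, where we cannot solve the equation. Remark \ref{rem-good} states what survives.
\item \emph{Exceptional primes:} We never use the cusps, so the exceptional primes of \cite{St} play no role. Studnia's conjecture that there are none is not settled here.
\end{enumerate}

Section \ref{sec1} proves Theorem \ref{thD}. Section \ref{sec2} computes abelian integrals on a supersingular annulus of $X_1(p)$. Section \ref{sec3} contains the global argument and the proofs of Theorems \ref{thC}, \ref{thB} and \ref{thA}.

\medskip
\noindent\textbf{Notations:}
\begin{itemize}[noitemsep,label=\tiny$\bullet$]
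\item $(K,D,e,j_0,\tau_0)$ is either $(\Q(\sqrt{-3}),3,3,0,\frac{-1+\sqrt{-3}}{2})$ or $(\Q(\sqrt{-1}),4,2,1728,\sqrt{-1})$. We write $\OO=\OO_K$, and $\Nm$ for the norm.
\item Except in Section \ref{sec-final}, $p\geq 11$ is a prime inert in $K$, that is, $p\equiv -1\bmod 2e$.
\item $v$ is the valuation of $\CC_p$ with $v(p)=1$. We put $N=p^2-1$ and fix $\varpi\in\Qbar_p$ with $\varpi^N=p$.
\item $M_k(R)$ and $S_k(R)$ are the modules of modular forms and of cusp forms of level one and weight $k$ over $R$.
\item $\sQ,\sR$ are the Eisenstein series of weights $4,6$ with constant term $1$. We put $(\sU,\sV)=(\sR,\sQ)$ if $e=3$ and $(\sU,\sV)=(\sQ,\sR)$ if $e=2$. Thus $\sU$ has weight $2e$, and $\sV(\tau_0)=0$.
\item For $r\in\Z$, we write $r^-=\max(0,-r)$.
\end{itemize}

\section{Taylor coefficients of modular forms at an elliptic point}\label{sec1}

\subsection{Reminders: Taylor expansions}

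Let $\partial$ be $12$ times the Serre derivative, so that $\partial \sQ=-4\sR$, $\partial\sR=-6\sQ^2$ and $\partial\Delta=0$. For $f$ of weight $k$, we define forms $f^{[n]}$ of weight $k+2n$ by the recursion of Rodriguez Villegas and Zagier:
\[f^{[0]}=f,\qquad f^{[1]}=\partial f,\qquad f^{[n+1]}=\partial f^{[n]}-n(n+k-1)\,\sQ f^{[n-1]}.\]
Let $c_n(f)$ be the value of the polynomial $f^{[n]}/n!$ at $(\sU,\sV)=(1,0)$, and let $\hat f(z)=\sum_n c_n(f)z^n$. For $n<p$, the linear form $c_n$ is $p$-integral, so it is also defined on $M_k(\F_p)$.

Choose $\Omega\in\CC$ with $\Omega^{2e}=\sU(\tau_0)$. The non-holomorphic Eisenstein series of weight two vanishes at $\tau_0$, so \cite[\S\S 5.1--5.2]{Z08} gives
\begin{equation}\label{eq-disc}
(1-w)^{-k}f\Big(\frac{\tau_0-\overline{\tau}_0w}{1-w}\Big)=\Omega^k\,\hat f\Big(-\frac{\pi\sqrt{D}\,\Omega^2}{6}\,w\Big).
\end{equation}
Hence $f\mapsto\hat f$ is multiplicative, and it extends to meromorphic forms. For $e=3$ the recursion gives
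\begin{equation}\label{eq-val3}
\begin{aligned}
\hat\sQ&=-4z+20z^4+\cdots,\\
-1728\hat\Delta&=1+8z^3+\tfrac{128}{5}z^6+\tfrac{256}{7}z^9+\tfrac{7936}{1925}z^{12}-\tfrac{421888}{7007}z^{15}+\cdots,
\end{aligned}
\end{equation}
and for $e=2$ it gives
\begin{equation}\label{eq-val2}
\begin{aligned}
\hat\sQ&=1+10z^2+\cdots,\qquad \hat\sR=-6z-28z^3+\cdots,\\
1728\hat\Delta&=1-6z^2+9z^4+\tfrac{72}{5}z^6-\tfrac{1782}{35}z^8+\cdots.
\end{aligned}
\end{equation}

\begin{lem}\label{lem-hasse}
Let $\sA\in M_{p-1}(\F_p)$ be the Hasse invariant. Then $c_1(\sA)\neq 0$, and $c_n(\sA)=0$ for all other $n<p$.
\end{lem}

\begin{proof}
The invariant $j_0$ is supersingular and $\sA$ has simple zeros, so $c_0(\sA)=0\neq c_1(\sA)$. By Swinnerton-Dyer's relation $\partial^2\sA=-\sQ\sA$ (see \cite{Se73}), the recursion gives $\sA^{[2]}=\sA^{[3]}=0$. All the later terms then vanish too.
\end{proof}

\subsection{Products of two Taylor coefficients}

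For a cusp form $f$, let $\MM(f)=\sum_{n\geq 1}T_nf\otimes q^n$. This is linear in $f$, and it equals $f\otimes f$ when $f$ is a normalized eigenform. Since $S_k(\Z)$ is saturated in $\Z[[q]]$, we obtain a map $\MM:S_k(R)\to S_k(R)\otimes S_k(R)$ for $R=\Z$, hence also for $R=\F_p$.

\begin{defi}\label{def-lambda}
We put $\lambda_{a,b}(f)=(c_a\otimes c_b)\MM(f)$. This is defined on $S_k(\CC)$, and on $S_k(\F_p)$ when $a,b<p$.
\end{defi}

\begin{prop}\label{prop-seesaw}
Let $h\equiv e\bmod 2e$. For $f\in S_{h-e-2}(\CC)$, one has
\begin{equation}\label{eq-I1}
(h-1)\,\lambda_{1,e+1}(f)=12\,\lambda_{0,e}(\partial f).
\end{equation}
For $f\in S_{h-3e-2}(\CC)$, one has
\begin{equation}\label{eq-I2}
(h-1)\,\lambda_{1,3e+1}(f)=\frac{(-1)^{e+1}12^{2e+1}e!}{D^e(3e+1)!}\,\lambda_{0,e}\big((h-1)f\,\partial\sU-(3e+1)\,\partial(\sU f)\big).
\end{equation}
\end{prop}

\begin{proof}
\emph{Step 1: Theta series.} For a positive integer $r\equiv e\bmod 2e$, let
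\[\theta_r=\frac1e\sum_{\alpha\in 1+\sqrt{-D}\,\OO}\alpha^rq^{\Nm\alpha/D}.\]
The analogous sum over the other invertible class modulo $\sqrt{-D}$ is $-\theta_r$. The sums over the non-invertible classes vanish, as one sees by multiplying $\alpha$ by a generator of $\OO^{\times}$. By Hecke's transformation formulas, $\theta_r$ is therefore a cusp form of weight $r+1$ for $\mathrm{SL}_2(\Z)$, with a character independent of $r$. Classically $\theta_e=\eta^{2e+2}$. It follows that $\partial\theta_e=0$ and $\theta_{3e}=\sU\theta_e$.

For $f$ of weight $k$, put $[f,\theta_r]=kf\,\partial\theta_r-(r+1)\theta_r\,\partial f$. In this expression one may replace $\partial$ by $12q\frac{d}{dq}$. We claim that, for a constant $C_h$ independent of $r$ and $f$,
\begin{align}
\lambda_{0,r}(f)&=C_h\,\frac{(-1)^{k/2}12^r}{r!\,D^{r/2}}\,\langle f\theta_r,\theta_h\rangle &&(k=h-r),\label{eq-P0}\\
\lambda_{1,r+1}(f)&=C_h\,\frac{(-1)^{k/2}12^{r+1}}{(h-1)(r+1)!\,D^{r/2}}\,\langle [f,\theta_r],\theta_h\rangle &&(k=h-r-2),\label{eq-P1}
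\end{align}
where $\langle\cdot,\cdot\rangle$ is the Petersson product. These formulas imply the proposition, because
\begin{align*}
[f,\theta_e]&=-(e+1)\,\theta_e\,\partial f,\\
[f,\theta_{3e}]&=\theta_e\big((k+3e+1)f\,\partial\sU-(3e+1)\,\partial(\sU f)\big).
\end{align*}

\emph{Step 2: Zagier's kernel.} It is enough to prove \eqref{eq-P0} and \eqref{eq-P1} for $k\geq 12$ and for the Poincar\'e series $f=P_n$. These satisfy $\langle f',P_n\rangle=(k-2)!\,(4\pi n)^{1-k}a_n(f')$ for all $f'\in S_k(\CC)$. Zagier's formula for the kernel of $T_n$ \cite[Theorem 1]{Z76} then reads
\[\MM(P_n)(\tau_1,\tau_2)=\frac{(-1)^{k/2}(k-1)!}{2(2\pi)^k}\sum_{ad-bc=n}(c\tau_1\tau_2+a\tau_1+d\tau_2+b)^{-k}.\]
Put $\tau_i=(\tau_0-\overline{\tau}_0w_i)/(1-w_i)$. Then
\[(1-w_1)(1-w_2)(c\tau_1\tau_2+a\tau_1+d\tau_2+b)=\beta-\overline{\alpha}w_1-\alpha w_2+\overline{\beta}w_1w_2,\]
where $\alpha=c\tau_0\overline{\tau}_0+a\tau_0+d\overline{\tau}_0+b$ and $\beta=\alpha+\sqrt{-D}\,(c\tau_0+d)$. The integral matrices of determinant $n$ correspond bijectively to the pairs $(\alpha,\beta)\in\OO^2$ such that $\alpha\equiv\beta\bmod\sqrt{-D}$ and $\Nm\beta-\Nm\alpha=Dn$. All the sums below are over these pairs.

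In $(\beta-\overline{\alpha}w_1-\alpha w_2+\overline{\beta}w_1w_2)^{-k}$, the coefficients of $w_2^r$ and of $w_1w_2^{r+1}$ are
\[\binom{k+r-1}{r}\frac{\alpha^r}{\beta^{k+r}}\qquad\text{and}\qquad\binom{k+r}{r+1}\frac{\alpha^r}{\beta^{k+r+2}}\big(k\Nm\alpha-(r+1)Dn\big).\]
Let $C=\frac12(h-1)!\,(-2\pi\Omega^2)^{-h}$. By \eqref{eq-disc}, we find in the two respective cases
\begin{align*}
\lambda_{0,r}(P_n)&=C\,\frac{(-1)^{k/2}12^r}{r!\,D^{r/2}}\sum\frac{\alpha^r}{\beta^{h}},\\
\lambda_{1,r+1}(P_n)&=C\,\frac{(-1)^{k/2}12^{r+1}}{(h-1)(r+1)!\,D^{r/2}}\sum 12\Big(\frac{k\Nm\alpha}{D}-(r+1)n\Big)\frac{\alpha^r}{\beta^{h}}.
\end{align*}

\emph{Step 3: Unfolding.} By Step 1, each of these two sums is twice its part with $\alpha\equiv\beta\equiv 1\bmod\sqrt{-D}$. Unfolding $P_n$ then shows that $\langle P_n\theta_r,\theta_h\rangle$ and $\langle[P_n,\theta_r],\theta_h\rangle$ are these two sums, multiplied by the same constant $\frac{(h-1)!\,D^h}{2e^2(4\pi)^h}$. This proves the claim.
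\end{proof}

\begin{rem}
As a check, let $e=3$, $h=21$ and $f=\Delta\sQ$. Omitting the factor $c_0(\Delta)^2$, one has $\lambda_{1,4}(f)=(-4)(-12)=48$ and $\lambda_{0,3}(\partial f)=-4\lambda_{0,3}(\Delta\sR)=80$. This agrees with \eqref{eq-I1}.
\end{rem}

\subsection{Non-vanishing modulo $p$}

The next proof uses the restriction of modular forms to the supersingular locus, as in \cite{Se96}.

\begin{prop}\label{prop-l0e}
If $p\geq 23$, then $\lambda_{0,e}$ is non-zero on $S_{p+1-2e}(\F_p)$.
\end{prop}

\begin{proof}
Let $k=p+1-2e$. Let $H=1/\sQ$ if $e=3$, and $H=\sQ/\sR$ if $e=2$. Then $g_0=\sA H$ lies in $M_k(\F_p)$. It vanishes at all the supersingular points except $j_0$. For a prime $\ell\neq p$, the operator $T_{\ell}-1-\ell^{k-1}$ maps $M_k$ into $S_k$. We let $f_{\ell}$ be the image of $g_0$ under this operator.

\emph{Step 1: If $\lambda_{0,e}=0$, then $c_e(f_{\ell})=0$ for every $\ell$.}

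Since $k<p$, no non-zero cusp form of weight $k$ is killed by $q\frac{d}{dq}$ \cite{Se73}. So the Fourier coefficients $a_n=a_1\circ T_n$ with $p\nmid n$ span the dual of $S_k(\F_p)$. We may thus write $c_e=a_1\circ T'$ on $S_k(\F_p)$, where $T'$ is a linear combination of such $T_n$. Then $\lambda_{0,e}=c_0\circ T'$.

Write $T=T'(T_{\ell}-1-\ell^{k-1})=\sum_{p\nmid n}nx_nT_n$, with $x_n\in\F_p$. Our assumption gives $c_0(Tg)=0$ for all $g\in M_k(\overline{\F}_p)$. It is enough to deduce that $Tg_0=0$, since $c_e(f_{\ell})=a_1(Tg_0)$.

Choose a pair $(E_s,\omega_s)$ over $\overline{\F}_p$ for each supersingular invariant $s$, and write $g(s)=g(E_s,\omega_s)$. For an isogeny $\varphi:E_s\to E_{s'}$, define $d(\varphi)$ by $\varphi^*\omega_{s'}=d(\varphi)\omega_s$. Then
\begin{equation}\label{eq-brandt}
(Tg)(s)=\sum_{s'}\frac{B(s,s')}{|\mathrm{Aut}\,E_{s'}|}\,g(s'),\qquad B(s,s')=\sum_{\varphi:E_s\to E_{s'}}x_{\deg\varphi}\,d(\varphi)^k.
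\end{equation}
The restriction map from $M_k(\overline{\F}_p)$ to forms of weight $k$ on the supersingular locus is bijective. Indeed its kernel is $\sA M_{2-2e}=0$, and its cokernel is dual to $S_{2e}=0$. Moreover, $B(j_0,s)$ vanishes automatically when $|\mathrm{Aut}\,E_s|\nmid k$. Hence the vanishing of $(Tg)(j_0)$ for all $g$ implies that $B(j_0,s)=0$ for all $s$.

An endomorphism $\alpha$ of a supersingular curve satisfies $d(\hat\alpha)=d(\alpha)^p$. Apply this to $\hat\varphi_1\varphi_2$, where $\varphi_1,\varphi_2:E_{j_0}\to E_s$ have degree prime to $p$. Since $d(\hat\varphi_1)d(\varphi_1)\in\F_p^{\times}$, we see that the ratio $\rho_s=d(\hat\varphi)/d(\varphi)^p$ does not depend on $\varphi$. As the $x_n$ lie in $\F_p$, it follows that
\[B(s,j_0)=\rho_s^k\,B(j_0,s)^p=0.\]
By \eqref{eq-brandt}, $Tg_0$ vanishes at every supersingular point. So $Tg_0=0$.

\emph{Step 2: One of $c_e(f_2)$ and $c_e(f_3)$ is non-zero.}

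In each line of the table below, $j_{\ell}$ is the only invariant other than $j_0$ which is $\ell$-isogenous to $j_0$ in characteristic zero. The quotient of $(T_{\ell}-1-\ell^{1-2e})H$ by $H$ is a rational function of $j$. It vanishes at infinity, and its only pole is a simple pole at $j_{\ell}$. Hence, for some constant $\delta$,
\[(T_{\ell}-1-\ell^{1-2e})H=-\delta H_{\ell},\qquad\text{where }H_{\ell}=H\cdot\Big(1-\frac{j-j_0}{j_{\ell}-j_0}\Big)^{-1}.\]
One reads off $\delta$ from the expansions
\[1/\sQ=1-240q+55440q^2-12793920q^3+\cdots,\qquad \sQ/\sR=1+744q+393768q^2+\cdots.\]

Write $\hat H_{\ell}$ as a constant times $z^{-1}(1+\xi z^e+\cdots)$. For $e=3$, \eqref{eq-val3} gives $\hat H=-\frac{1}{4z}(1+5z^3+\cdots)$ and $\hat\jmath=110592z^3+\cdots$. For $e=2$, \eqref{eq-val2} gives $\hat H=-\frac{1}{6z}(1+\frac{16}{3}z^2+\cdots)$ and $\hat\jmath-1728=62208z^2+\cdots$. We obtain:
\[
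\begin{array}{c|c|c|c|c}
e&\ell&j_{\ell}&\delta&\xi\\\hline
3&2&54000&33/32&881/125\\
3&3&-12288000&253/243&4991/1000\\
2&2&287496&11/8&272/49
\end{array}
\]
We use the second line if $e=3$ and $p=881$, and a line with $\ell=2$ otherwise. Then $j_{\ell}-j_0$, $\delta$ and $\xi$ are $p$-adic units, because $p\geq 23$, $881$ is prime, $4991=7\cdot23\cdot31$ and $272=2^4\cdot17$. Comparing $q$-expansions gives $f_{\ell}=-\delta\sA H_{\ell}$. By Lemma \ref{lem-hasse}, $c_0(f_{\ell})\neq0$ and $c_e(f_{\ell})=\xi\, c_0(f_{\ell})\neq 0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thD}]
Suppose that both linear forms vanish. We apply Proposition \ref{prop-seesaw} with $h=p+1-e$; all its constants are then $p$-adic units. By \eqref{eq-I1}, $\lambda_{0,e}$ vanishes on $\partial S_{p-1-2e}(\F_p)$. By \eqref{eq-I2}, it then vanishes on $(\partial\sU)\cdot S_{p-1-4e}(\F_p)$ as well.

These two subspaces span $S_{p+1-2e}(\F_p)$. Indeed, a form of weight divisible by $2e$ is a polynomial in $\sU$ and $\sV^e$, and $\partial\sU$ is a unit times $\sV^{e-1}$. So the second subspace contains the kernel of $c_0$. The first one contains $\partial(\Delta\sV\sU^{(p-23)/(2e)})$, on which $c_0$ is non-zero. This contradicts Proposition \ref{prop-l0e}.
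\end{proof}

\section{Abelian integrals on a supersingular annulus of $X_1(p)$}\label{sec2}

\subsection{A coordinate on the deformation space}

Let $E_{\circ}$ be the curve $y^2=x^3+\frac{1}{864}$ if $e=3$, and $y^2=x^3-\frac{x}{48}$ if $e=2$. With the differential $\frac{dx}{2y}$, it satisfies $(\sU,\sV)=(1,0)$. It has good supersingular reduction at $p$.

Let $G=G_t$ be the $p$-typical formal group law over $\Z_p[[t]]$ with
\[[p](X)=pX+_GtX^p-_GX^{p^2}\]
(see \cite[A2.2.4]{Rav}). It is a universal deformation of a formal group of height two. By homogeneity,
\begin{equation}\label{eq-sym}
X\mapsto\zeta X\ \text{ is an isomorphism }G_t\to G_{\zeta^{1-p}t}\ \text{ for every }\zeta\in\mu_N.
\end{equation}
On $G_0$ and on the formal group of $E_{\circ}$, the endomorphism $[-p]$ reduces to $X^{p^2}$. By the Lubin--Tate lemma, these groups are strictly isomorphic over $\Z_p$. The Serre--Tate theorem then gives an elliptic curve $\EE=\EE_t$ over $\Z_p[[t]]$, with formal group $G$ and with $\EE_0=E_{\circ}$. It is the universal deformation of the reduction of $E_{\circ}$. The automorphism group $\mu_{2e}$ of that reduction acts through \eqref{eq-sym}, and $j(\EE)-j_0$ is a unit times $t^e$.

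Let $\omega$ be the invariant differential of $\EE$ equal to $dX$ at the origin. The Hasse invariant of $(\EE,\omega)$ is $t$. The next lemma says that $t$ agrees to high order with the period coordinate; compare \cite{GH}.

\begin{lem}\label{lem-period}
There is $\kappa\in\Z_p^{\times}$ such that $f(\EE,\omega)\equiv\hat f(\kappa t)\bmod t^{p+1}$ for all $k$ and all $f\in M_k(\Q_p)$. The Kodaira--Spencer map sends $\omega^2$ to a unit of $\Z_p[[t^{p+1}]]$ times $dt$.
\end{lem}

\begin{proof}
The de Rham cohomology of $\EE$, with its filtration and its connection, depends functorially on $G$ \cite{MM}. By \eqref{eq-sym}, the Picard--Fuchs equation of $\omega$ is invariant under $t\mapsto\zeta t$ for $\zeta\in\mu_{p+1}$. Its solutions $\phi_0=1+O(t^2)$ and $\phi_1=t+O(t^2)$ therefore satisfy $\phi_0,\phi_1/t\in\Q_p[[t^{p+1}]]$. The Kodaira--Spencer coefficient is a unit, and it is proportional to their Wronskian. This proves the last assertion.

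The left-hand side of \eqref{eq-disc} is the value of $f$ on the lattice spanned by $1-w$ and $\tau_0-\overline{\tau}_0w$. So the curve over $\Q[[z]]$ with invariants $(\hat\sQ,\hat\sR)$ has a Picard--Fuchs equation with solutions $1$ and $z$. Since $\hat\sV$ has a simple zero, this curve is a universal deformation of $E_{\circ}$ in characteristic zero. Hence there are $z(t)\in t\Q_p[[t]]$ and $\phi\in1+t\Q_p[[t]]$ such that
\[f(\EE,\omega)=\phi^{-k}\hat f(z(t))\quad\text{for all }f,\]
and $\phi$ and $z(t)\phi$ solve the Picard--Fuchs equation of $\omega$.

Both $\sU(\EE,\omega)$ and $\hat\sU$ are power series in the $e$-th power of the variable. Thus $\phi=1+O(t^2)$, so that $\phi=\phi_0$ and $z(t)=\kappa\phi_1/\phi_0$ for some $\kappa$. Finally $\kappa$ is a unit, because $\sV(\EE,\omega)$ is a unit times $t$.
\end{proof}

The equation $[p](X)=0$ can be written as
\begin{equation}\label{eq-tors}
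tX^p=X^{p^2}-_GpX=X^{p^2}-pX+pX^{p^2+1}\Phi(t,X),\qquad\Phi\in\Z_p[[t,X]].
\end{equation}
By successive approximation, its solutions with $v(t)>0$ and $0<v(X)<\infty$ form the graph of an analytic function $t(X)$ on the annulus
\[\mathcal{A}=\Big\{0<v(X)<\frac{1}{p-1}\Big\}.\]
Let $X_1(p)/\Q$ be the modular curve classifying pairs $(E',x)$ with $x$ of order $p$. The map $X\mapsto(\EE_{t(X)},X)$ is defined over $\Q_p$. It identifies $\mathcal{A}/\mu_{2e}$ with the annulus $\{v(j-j_0)>0\}$ of $X_1(p)$.

\begin{lem}\label{lem-points}
There is a series $y\in1+\epsilon\,\Z_p[\varpi][[\epsilon]]$, congruent to $1-\epsilon$ modulo $(p,\epsilon^p)$, with the following property. For $v(u)\geq0$, the non-zero $p$-torsion points of $G_{pu}$ are the
\[X_{\zeta}(u)=\zeta\varpi\cdot y\big((\zeta\varpi)^{p-1}u\big),\qquad\zeta\in\mu_N.\]
\end{lem}

\begin{proof}
Put $t=pu$, $X=\varpi y$ and $\epsilon=\varpi^{p-1}u$ in \eqref{eq-tors}, and divide by $pX$. We get an equation over $\Z_p[\varpi]$ which reduces modulo $p$ to $\epsilon y^{p-1}=y^N-1$. When $\epsilon=0$ it has the simple root $y=1$, so Hensel's lemma gives the series $y$. Modulo $(p,\epsilon^p)$ we have $(1-\epsilon)^p=1$, so $1-\epsilon$ solves the equation there. This settles the case $\zeta=1$. The other points are obtained from \eqref{eq-sym}.
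\end{proof}

\subsection{Laurent expansions of differentials}\label{sec-laurent}

Fix an even weight $k$ such that $12\leq k\leq p-1$ or $(p,k)=(11,12)$. We put
\[m=p+1-k,\qquad n_r=m+r(p-1)\quad(r\in\Z).\]
Note that $0\leq m\leq p-11$.

For $(E',x)\in X_1(p)$, the curve $E'/\langle x\rangle$ carries an embedding of $\mu_p$. Evaluating a cusp form $g$ of weight two for $\Gamma_1(p)$ on this quotient gives a differential $\omega_g$ on $X_1(p)$, defined over the field of Fourier coefficients of $g$. Let $\Sc$ be the module of such forms with $q$-expansion in $\Z_p[[q]]$, whose character is the $(k-2)$-th power of the Teichm\"uller character.

We use the following facts; see \cite[V.2]{DR} and \cite[\S\S5, 7, 8]{Gr}.
\begin{itemize}[noitemsep,label=\tiny$\bullet$]
\item Over $\Z_p[\mu_p]$, the curve $X_1(p)$ has a semistable model. Its special fibre consists of two Igusa curves $I$ and $I'$, crossing at the supersingular points. We let $I$ be the one on which $x$ generically generates an \'etale subgroup.
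\item The module $\mathcal{L}$ of sections of the dualizing sheaf is the cotangent space of the N\'eron model of $J_1(p)$ over $\Z_p[\mu_p]$. So it is stable under Hecke operators, diamond operators and $\mathrm{Gal}(\Q_p(\mu_p)/\Q_p)$. It surjects onto the regular differentials of the special fibre.
\item On $I$ there is a form $\mathsf{a}$ of weight one, with $q$-expansion $1$ and character $d\mapsto d^{-1}$, such that $\mathsf{a}^{p-1}=\sA$. For $g\in\Sc$, the differential $\omega_g$ is integral along $I$. If the $q$-expansion of $g$ reduces to $f\in S_k(\F_p)$, then $g$ reduces on $I$ to $f\mathsf{a}^{2-k}$.
\end{itemize}

\begin{lem}\label{lem-laurent}
For $g\in\Sc$, the pull-back of $\omega_g$ to $\mathcal{A}$ has the form $\sum_{r\in\Z}\gamma_r(g)X^{n_r}\frac{dX}{X}$. One has $\gamma_r(g)\in\Z_p$, and $\gamma_r=0$ unless $2e\mid n_r$. Moreover:
\begin{enumerate}[noitemsep,label=(\roman*)]
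\item There is $\kappa_0\in\Z_p^{\times}$ such that, if $g$ reduces to $f\in S_k(\F_p)$, then $\gamma_r(g)\equiv\kappa_0\kappa^rc_r(f)\bmod p$ for $0\leq r<p$.
\item Every $f\in S_k(\F_p)$ has a lift $g\in\Sc$ such that $v(\gamma_r(T_ng))\geq r^-$ for all $r\in\Z$ and $n\geq1$.
\end{enumerate}
\end{lem}

\begin{proof}
The end $v(X)\to0$ of $\mathcal{A}$ corresponds to $I$. So the Laurent coefficients of $\omega_g$ lie in $\Z_p$, and their reductions give the expansion of the reduction of $\omega_g$ on $I$.

Over $\F_p((X))$, equation \eqref{eq-tors} gives $t=s^p$ with $s=X^{p-1}$. Thus $\EE_t=\EE_s^{(p)}$. The point $X$ generates the kernel of Verschiebung, so the quotient of $\EE_t$ by this point is $\EE_s$. Since $\sA(\EE_s,\omega)=s$, the value of $\mathsf{a}$ is a non-zero constant times $X$.

The diamond operators multiply $X$ by Teichm\"uller representatives. Comparing with the character of $\mathsf{a}$, we see that the exponents occurring in $\omega_g$ are congruent to $2-k\equiv m$ modulo $p-1$. They are divisible by $2e$, because $\omega_g$ comes from $\mathcal{A}/\mu_{2e}$.

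If $g$ reduces to $f$, Lemma \ref{lem-period} shows that $\omega_g$ reduces to a fixed non-zero constant times
\[X^{2-k}\Big(\sum_{r<p}c_r(f)(\kappa s)^r+O(s^p)\Big)ds=-X^m\Big(\sum_{r<p}c_r(f)(\kappa s)^r+O(s^p)\Big)\frac{dX}{X}.\]
This proves (i).

We next show that every $f$ has a lift $g\in\Sc$ with $\omega_g\in\mathcal{L}$. If $(p,k)=(11,12)$, the newform of level $11$ is such a lift of $\Delta$. Otherwise $m>0$. The calculation above, made at each supersingular point, then shows that $f\mathsf{a}^{2-k}$ is a holomorphic differential on $I$. Extend it by zero on $I'$ and lift it to $\mathcal{L}$. Then project onto the required character and average under $\mathrm{Gal}(\Q_p(\mu_p)/\Q_p)$. Both groups involved have order prime to $p$, and neither operation changes the $q$-expansion modulo the maximal ideal. This gives $g$.

The differential of each $T_ng$ also lies in $\mathcal{L}$, so its quotient by $\frac{dX}{X}$ is bounded by $1$ on $\mathcal{A}$. Letting $v(X)$ tend to $\frac{1}{p-1}$, we find $v(\gamma_r(T_ng))\geq-r-\frac{m}{p-1}$. This valuation is a non-negative integer or $\infty$, and $m<p-1$. This proves (ii).
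\end{proof}

Consider a linear form $\sum_rw_r\gamma_r$ on $\Sc\otimes\CC_p$, given by a convergent series. We call it \emph{integral} if $\inf_r\big(v(w_r)+\frac12r^-\big)\geq0$, and \emph{small} if this infimum is positive. We write $\ell\approx\ell'$ when $\ell-\ell'$ is small. For instance, $\gamma_r$ is small for $r<0$.

\begin{cor}\label{cor-tensor}
Let $f\in S_k(\F_p)$. There is a tensor $\MM_f\in\Sc\otimes\Sc$ with the following properties:
\begin{enumerate}[noitemsep,label=(\roman*)]
\item it is a $\Qbar_p$-linear combination of tensors $g'\otimes g'$, where the $g'$ are newforms;
\item if $\ell$ and $\ell'$ are integral, then $(\ell\otimes\ell')\MM_f$ has non-negative valuation, and the valuation is positive if one of them is small;
\item for $0\leq r,s<p$, one has $(\gamma_r\otimes\gamma_s)\MM_f\equiv\kappa_0^2\kappa^{r+s}\lambda_{r,s}(f)\bmod p$.
\end{enumerate}
\end{cor}

\begin{proof}
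Take $g$ as in Lemma \ref{lem-laurent} (ii), and let $\MM_f=\sum_nT_ng\otimes q^n$. The newforms give a basis of $\Sc\otimes\Qbar_p$, whence (i). The tensor lies in $\Sc\otimes\Sc$ because $\Sc$ is saturated in $\Z_p[[q]]$. Since $T_ng$ reduces to $T_nf$, it reduces to $\MM(f)$. So (iii) follows from Lemma \ref{lem-laurent} (i).

The form $(\gamma_r\otimes1)\MM_f=\sum_n\gamma_r(T_ng)q^n$ lies in $p^{r^-}\Sc$. Hence $(\gamma_r\otimes\gamma_s)\MM_f$ has valuation at least $r^-$. By symmetry its valuation is also at least $s^-$, so at least $\frac12(r^-+s^-)$. This gives (ii).
\end{proof}

\subsection{Character sums of abelian integrals}

We call an integer $a$ \emph{admissible} if $1\leq a\leq p-2$ and $a-m\not\equiv0,1\bmod p$. Then $n_a\equiv m-a\bmod p$ is a unit, and
\begin{equation}\label{eq-range}
p-1\leq n_a\leq p^2-2p-9.
\end{equation}
For $a$ admissible and $u\in\Qbar_p$ with $v(u)>0$, we define a linear form $L_a(u)$ on $\Sc\otimes\CC_p$ by
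\[L_a(u)(g)=\frac{n_a}{N\varpi^{n_a}}\sum_{\zeta\in\mu_N}\zeta^{-n_a}\int^{(\EE_{pu},\,X_{\zeta}(u))}\omega_g.\]
The integral is the abelian integral, given by the logarithm of $J_1(p)$. Its base point is irrelevant, since $\sum_{\zeta}\zeta^{-n_a}=0$.

\begin{prop}\label{prop-expansion}
One has $L_a(u)=\sum_{i\geq0}\ell_{a,i}\,u^i$, for linear forms $\ell_{a,i}$ such that:
\begin{enumerate}[noitemsep,label=(\roman*)]
\item $\ell_{a,i}=0$ unless $2e\mid n_a+2i$;
\item $\ell_{a,0}$ is integral, and $\ell_{a,0}\approx\gamma_a$ if $a-m\not\equiv-1\bmod p$;
\item $i\,\ell_{a,i}$ is integral for $i\geq1$, and $\ell_{a,i}\approx\binom{a-m}{i}\gamma_{a-i}$ for $1\leq i<p$.
\end{enumerate}
\end{prop}

\begin{proof}
On an annulus, the abelian integral differs from the termwise primitive by an affine function of the valuation of the parameter \cite[\S 7]{Sto}. All the $X_{\zeta}(u)$ have valuation $1/N$, so we may integrate term by term.

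For $n\in\Z$, write
\[y^{n-1}\frac{dy}{d\epsilon}=\sum_{i\geq1}i\,y_i(n)\,\epsilon^{i-1},\]
and put $y_0(n)=1/n$ for $n\neq0$. Thus $\sum_iy_i(n)\epsilon^i=y^n/n$ for $n\neq 0$, and $\sum_{i\geq 1}y_i(0)\epsilon^i=\log y$. By Lemma \ref{lem-points}, we have $i\,y_i(n)\in\Z_p[\varpi]$ for $i\geq1$, and
\begin{equation}\label{eq-yi}
i\,y_i(n)\equiv(-1)^i\binom{n-1}{i-1}\bmod p\qquad(1\leq i<p).
\end{equation}
In the primitive at $X_{\zeta}(u)$, the term of index $(r,i)$ is $\gamma_r\,y_i(n_r)(\zeta\varpi)^{n_{r+i}}u^i$. Summing over $\zeta$ keeps the terms with $r+i\equiv a\bmod p+1$. Hence
\begin{equation}\label{eq-lai}
\ell_{a,i}=n_a\sum_{l\in\Z}p^l\,y_i(n_r)\,\gamma_r,\qquad\text{where }r=a-i+l(p+1).
\end{equation}
Here $n_r=n_a-i(p-1)+lN\equiv n_a+2i\bmod 2e$, which gives (i).

For $l<0$ we have $r^-\geq|l|(p+1)-a$, so
\[l+\tfrac12r^-\geq\tfrac12\big(|l|(p-1)-a\big)\geq5(|l|-1)+\tfrac12.\]
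Therefore $p^l\gamma_r$ is small for every $l\neq0$, uniformly in $l$. By \eqref{eq-yi}, for $1\leq i<p$, the coefficient of the term $l=0$ in \eqref{eq-lai} is congruent to
\[(m-a)\frac{(-1)^i}{i}\binom{m-a+i-1}{i-1}=\binom{a-m}{i}.\]
This gives (iii).

For $i=0$ we must also take into account the denominator $n_r=n_a+lN$. If $|l|\geq3$, then $0<|n_r|<(|l|+1)p^2\leq p^{|l|}$, so $v(n_r)<|l|$. If $|l|\leq2$, then $v(n_r)\leq1$ by \eqref{eq-range}, since $n_r\equiv n_a-l\bmod p^2$. So the terms with $|l|\geq2$ are small. For $l=-1$, the integer $n_r\equiv m-a+1\bmod p$ is a unit because $a$ is admissible, and the term is small. For $l=1$ the term is integral, and it is small unless $p\mid m-a-1$. This gives (ii).
\end{proof}

\section{The Chabauty argument}\label{sec3}

Until Section \ref{sec-final}, $E$ and $F$ are as in Theorem \ref{thC}, and $\iota:E[p]\to F[p]$ is an isomorphism of $G_K$-modules. We fix an embedding $\Qbar\subset\Qbar_p$ and identify $E$ with $\EE_0$ over $\Qbar$. We also fix an arithmetic Frobenius element $\sigma\in G_{\Q_p}$ with $\sigma\varpi=\varpi$.

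\subsection{The position of $F$ at $p$}

The next lemma is close to \cite[Appendix B]{LFL} and \cite[\S3]{FL}. We give a proof because we work over $K$ and need to keep track of $\iota$. The prime $11$ is inert in both of our quadratic fields. For $p=11$, a dash marks the objects of Sections \ref{sec1} and \ref{sec2} attached to the field other than $K$.

\begin{lem}\label{lem-position}
There are $\zeta_0\in\mu_N$ and $u\in\Qbar_p$ with $v(u)\geq\frac13$ such that, over $\Qbar_p$, one of the following holds:
\begin{enumerate}[noitemsep,label=(\Roman*)]
\item $F\simeq\EE_{pu}$, and $\iota(X_{\zeta}(0))=X_{\zeta_0\zeta}(u)$ for all $\zeta\in\mu_N$;
\item $p=11$, $u\neq0$, $F\simeq\EE'_{pu}$, and $\iota(X_{\zeta}(0))=X_{\zeta_0\zeta^p}(u)$ for all $\zeta\in\mu_N$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $I_p$ be the inertia group. Let $\omega_2:I_p\to\F_{p^2}^{\times}$ be the fundamental character, given by the action on $\varpi$.

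For a curve $C/K$ with potentially good reduction at $p$, let $\varepsilon_C$ be the character by which $I_p$ acts on the tangent line of the reduction of a good model. Its order divides $4$ or $6$. One has $\varepsilon_C^2=1$ if and only if a quadratic twist of $C$ has good reduction. If the order is $3$ or $6$, the reduction has $j=0$; if it is $4$, the reduction has $j=1728$. Suppose that the formal group of the good model is $G_t$ with $v(t)\geq1$. By Lemma \ref{lem-points}, the reduction of $X/\varpi$ then identifies $C[p]$ with $\F_{p^2}$, and $I_p$ acts by $\omega_2\varepsilon_C$ (see \cite[\S1]{Se72}).

This applies to $E$. The character $\omega_2^{p-1}$ has order $p+1\geq12$, so $\omega_2\varepsilon_E$ does not take its values in $\F_p^{\times}$. Hence $F[p]\simeq E[p]$ has no $I_p$-stable line. It follows that $F$ has potentially good supersingular reduction, and that it has no canonical subgroup. Over an extension of degree at most $6$ of $\widehat{\Q_p^{nr}}$, its formal group is therefore $G_t$ with $v(t)\geq\frac{p}{p+1}>\frac56$. This forces $v(t)\geq1$.

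We can now view $\iota$ as an additive bijection $x\mapsto\alpha x+\alpha'x^p$ of $\F_{p^2}$. By equivariance there are two possibilities. Either $\alpha'=0$ and $\varepsilon_F=\varepsilon_E$, or $\alpha=0$ and $\varepsilon_E\varepsilon_F=\omega_2^{p-1}$. In the first case $\varepsilon_F^2\neq 1$, so $j(F)$ reduces to $j_0$. In the second case $p+1$ divides $12$. So $p=11$ and $\varepsilon_E\varepsilon_F$ has order $12$, whence $\varepsilon_F^2\neq1$ and $j(F)$ reduces to $j_0'$.

In the first case we get $F\simeq\EE_{pu}$ with $v(u)\geq0$, and $v(j(F)-j_0)=e+e\,v(u)$ is an integer or $\infty$. If it were equal to $e$, the discriminant of $F$ would have valuation divisible by $6$, contradicting $\varepsilon_F^2\neq1$. So $v(u)\geq1/e$, and (I) holds.

The same argument applies in the second case, and it remains to see that $u\neq0$ there. The image of $G_K$ in $\mathrm{Aut}(F[p])$ is abelian and contains non-scalar elements of $\F_{p^2}^{\times}$, so it is contained in $\F_{p^2}^{\times}$. If $u$ were zero, $F$ would have complex multiplication by $K'$, and this inclusion would force $K'\subset K$.
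\end{proof}

\subsection{Heegner points and a vanishing determinant}

Let $g$ be a newform of weight two with coefficients in $\Qbar_p$, and let $A_g/\Q$ be the associated abelian variety. We write $\MW(g)=A_g(\Qbar)\otimes_{\mathrm{End}(A_g)}\Qbar_p$. This is a $G_{\Q}$-module, and twisting $g$ by a Dirichlet character twists $\MW(g)$ by the corresponding Galois character. We need the following case of \cite[Theorem 3.2]{Nek}.

\begin{theo}[Nekov\'a\v r]\label{th-nek}
Let $Y/\Q$ be the modular curve attached to an open subgroup of $\mathrm{GL}_2(\hat\Z)$ containing the scalars. Let $g$ be a newform of weight two, with trivial character and without complex multiplication. Let $\pi:Y\to A_g$ be a $\Q$-morphism sending the cusps to zero. Let $z\in Y$ be a point with complex multiplication by $K$, and let $\chi$ be a character of $\mathrm{Gal}(K(z)/K)$. If the $\chi$-component of $\pi(z)$ in $\MW(g)$ is non-zero, then the subspace of $\MW(g)$ on which $G_K$ acts by $\chi$ has dimension one.
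\end{theo}

Let $x_0=X_1(0)\in E[p]$ be the point with parameter $\varpi$, and let $\psi:G_K\to(\OO/p)^{\times}$ give the action on $E[p]$. For a non-trivial character $\beta:(\OO/p)^{\times}/\OO^{\times}\to\Qbar_p^{\times}$, put
\[P_E=\sum_{c\in(\OO/p)^{\times}}\beta(c)^{-1}[E,cx_0],\qquad P_F=\sum_{c\in(\OO/p)^{\times}}\beta(c)^{-1}[F,\iota(cx_0)].\]
These are elements of $J_1(p)(\Qbar)\otimes\Qbar_p=\bigoplus_g\MW(g)$, where $g$ runs through the newforms of weight two for $\Gamma_1(p)$. The group $G_K$ acts on both of them by $\beta\circ\psi$.

\begin{prop}\label{prop-dependent}
In each summand $\MW(g)$, the components of $P_E$ and $P_F$ are linearly dependent.
\end{prop}

\begin{proof}
We may assume that the component of $P_E$ is non-zero. We reduce to Theorem \ref{th-nek} by twisting. Since $\beta(-1)=1$, there is a character $\mu$ of $\F_p^{\times}$ with $\mu^2=\beta_{|\F_p^{\times}}$. The character $\xi=\beta\cdot(\mu\circ\Nm)^{-1}$ is then trivial on $\F_p^{\times}\OO^{\times}$.

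Let $Y$ be the modular curve classifying elliptic curves with a basis $(x,x')$ of their $p$-torsion, up to scalars. Complete $x_0$ to a basis $(x_0,x_0')$ of $E[p]$, and let $z_c=(E,cx_0,cx_0')\in Y$. The character $\psi$ surjects onto $(\OO/p)^{\times}/\OO^{\times}$. Hence $Z=\sum_c\xi(c)^{-1}[z_c]$ is a non-zero multiple of the $(\xi\circ\psi)$-component of $z_1$.

For a point $(E',x,x')$ of $Y$, define $n\in\F_p^{\times}$ by the relation $\langle x,x'\rangle=\langle x_0,x_0'\rangle^n$ between Weil pairings. Put
\[\Psi(E',x,x')=\sum_{d\in\F_p^{\times}}\mu(nd^2)^{-1}[E',dx].\]
This is a linear combination of correspondences from $Y$ to $X_1(p)$. It intertwines the Hecke operators away from $p$, and the Galois actions, up to the twist by $\mu$. Moreover $\Psi(Z)=(p-1)P_E$.

Modulo cusps, $Z$ therefore has a non-zero isotypic component for the corresponding twist $g_1$ of $g$, which has trivial character. So $\pi(Z)\neq0$ in $\MW(g_1)$ for some $\pi:Y\to A_{g_1}$. A newform of weight two and level $p$ has no complex multiplication (see for instance \cite[\S1.3]{St}), so neither has $g_1$. By Theorem \ref{th-nek}, the $(\xi\circ\psi)$-eigenspace of $\MW(g_1)$ is a line. Since $\Nm\circ\psi$ is the cyclotomic character, twisting back shows that the $(\beta\circ\psi)$-eigenspace of $\MW(g)$ is a line.
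\end{proof}

Let $k$ and $m$ be as in Section \ref{sec-laurent}. We call $(a,b)$ an \emph{admissible pair} if $a$ and $b$ are admissible, $a+b\equiv m\bmod p+1$, and $2e\mid n_a$. Then $n_b\equiv pn_a\bmod N$, so $(b,a)$ is an admissible pair too.

\begin{cor}\label{cor-det}
Let $(a,b)$ be an admissible pair, and let $g\in\Sc\otimes\Qbar_p$ be a newform. The following identities hold when all the linear forms are evaluated at $g$. In case (I),
\begin{equation}\label{eq-detI}
L_a(u)\,L_b(0)=L_a(0)\,L_b(\sigma u).
\end{equation}
In case (II),
\begin{equation}\label{eq-detII}
n_b^{-2}\varpi^{2n_b}L'_b(u)\,L_b(0)=n_a^{-2}\varpi^{2n_a}L_a(0)\,L'_a(\sigma u).
\end{equation}
\end{cor}

\begin{proof}
Identify $(\OO/p)^{\times}$ with $\mu_N$, so that $\zeta x_0=X_{\zeta}(0)$, and take $\beta(\zeta)=\zeta^{n_a}$. Integration of $\omega_g$ gives two $\Qbar_p$-linear forms on $J_1(p)(\Qbar)\otimes\Qbar_p$. The form $\log_1$ uses our embedding $\Qbar\subset\Qbar_p$, and the form $\log_2$ uses its composite with $\sigma$. The Hecke operators are defined over $\Q$, so both forms factor through the same summand. By Proposition \ref{prop-dependent},
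\[\log_1P_F\cdot\log_2P_E=\log_1P_E\cdot\log_2P_F.\]
Write $\tilde L_a=N\varpi^{n_a}n_a^{-1}L_a$. One has $\sigma X_{\zeta}(u)=X_{\zeta^p}(\sigma u)$ and $n_b\equiv pn_a\bmod N$. Hence
\[(\log_1P_E,\log_2P_E)=\big(\tilde L_a(0),\tilde L_b(0)\big).\]
In the same way, $(\log_1P_F,\log_2P_F)$ is $\zeta_0^{n_a}\big(\tilde L_a(u),\tilde L_b(\sigma u)\big)$ in case (I), and $\zeta_0^{n_b}\big(\tilde L'_b(u),\tilde L'_a(\sigma u)\big)$ in case (II).
\end{proof}

\subsection{Proof of Theorem \ref{thC}}

\emph{Step 1: Case (II) does not occur.}

In this case $p=11$. We take $k=12$, so that $m=0$, and we evaluate all the linear forms at the newform of level $11$, which lifts $\Delta$. Let $(a,b)=(3,9)$ if $e=3$, and $(a,b)=(4,8)$ if $e=2$.

Neither $n_a$ nor $n_b$ is divisible by $2e'$, so $\ell'_{a,0}=\ell'_{b,0}=0$. By \eqref{eq-val3} and \eqref{eq-val2}, $c_a(\Delta)$ and $c'_{a-1}(\Delta)$ are $11$-adic units. Since $v(u)\geq\frac13$, we have $v(u^i/i)>v(u)$ for $i\geq2$. Proposition \ref{prop-expansion} and Lemma \ref{lem-laurent} now give
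\[v(L_a(0))=0,\quad v(L'_a(\sigma u))=v(u),\quad v(L_b(0))\geq0,\quad v(L'_b(u))\geq v(u).\]
As $n_b>n_a$, this contradicts \eqref{eq-detII}.

\medskip
\emph{Step 2: The leading term in case (I).}

Suppose from now on that $u\neq0$; we look for a contradiction. Let $\nu=(\sigma u/u)^e$, which is a unit. Let $(a,b)$ be an admissible pair and let $f\in S_k(\F_p)$. By \eqref{eq-detI} and Corollary \ref{cor-tensor} (i), the two bilinear forms
\[\frac{L_a(u)-L_a(0)}{u^e}\otimes L_b(0)\qquad\text{and}\qquad\nu\,L_a(0)\otimes\frac{L_b(\sigma u)-L_b(0)}{(\sigma u)^e}\]
agree on $\MM_f$. By Proposition \ref{prop-expansion}, $L_a$ and $L_b$ are power series in $u^e$. For $i\geq2e$ we have $v(u^{i-e}/i)\geq\frac i6-v(i)>0$. Corollary \ref{cor-tensor} (ii) therefore gives
\begin{equation}\label{eq-leading}
\binom{a-m}{e}(\gamma_{a-e}\otimes\ell_{b,0})\MM_f\equiv\nu\binom{b-m}{e}(\ell_{a,0}\otimes\gamma_{b-e})\MM_f
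\end{equation}
modulo elements of positive valuation.

\medskip
\emph{Step 3: The primes $p\geq23$.}

By Theorem \ref{thD}, there are $m\in\{2e+2,4e+2\}$ and $f\in S_{p+1-m}(\F_p)$ with $\lambda_{1,m-1-e}(f)\neq0$. In particular $k=p+1-m\geq12$. The pair $(a,b)=(1,m-1)$ is admissible.

The left-hand side of \eqref{eq-leading} has positive valuation, because $\gamma_{1-e}$ is small and $\ell_{b,0}$ is integral. On the right-hand side, $\ell_{1,0}\approx\gamma_1$ and $\binom{-1}{e}=\pm1$. By Corollary \ref{cor-tensor} (iii), this side is congruent to a unit times $\lambda_{1,m-1-e}(f)$. So it is a unit, which is a contradiction.

\medskip
\emph{Step 4: The primes $11$, $17$ and $19$.}

We take $k=12$, $f=\Delta$, and the admissible pairs in the table below. In each line, neither $a-m$ nor $b-m$ is congruent to $-1$ modulo $p$, so $\ell_{a,0}\approx\gamma_a$ and $\ell_{b,0}\approx\gamma_b$. Write $d_n=c_n(\Delta)/c_0(\Delta)$, and put
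\[x_1=\binom{a-m}{e}d_{a-e}\,d_b,\qquad x_2=\binom{b-m}{e}d_a\,d_{b-e}.\]
Applying \eqref{eq-leading} to $(a,b)$ and to $(b,a)$, we get $x_1\equiv\nu x_2$ and $x_2\equiv\nu x_1$. Hence $x_1\equiv\pm x_2\bmod p$. But \eqref{eq-val3} and \eqref{eq-val2} give:
\[
\begin{array}{c|c|c|c|c|c}
p&e&m&(a,b)&x_1\bmod p&x_2\bmod p\\\hline
11&3&0&(3,9)&2&8\\
11&2&0&(4,8)&0&1\\
17&3&6&(9,15)&4&8\\
19&2&8&(2,6)&6&9
\end{array}
\]
This is again a contradiction.

\medskip
\emph{Step 5: Conclusion.}

We have shown that (I) holds with $u=0$. So $j(F)=j_0$, and $\iota$ is $\OO$-linear. The curve $F$ is thus the twist of $E$ by a character $\delta:G_K\to\OO^{\times}$, and $\psi\delta\equiv\psi\bmod p$. Since $\OO^{\times}$ injects into $(\OO/p)^{\times}$, we get $\delta=1$ and $F\simeq E$. \hfill$\Box$

\begin{rem}\label{rem-good}
The assumption on the reduction of $E$ was used only in Lemma \ref{lem-position}. Let $E/K$ be any curve with $j(E)=j_0$, and let $F/K$ be congruent to $E$ modulo $p$. If $v(j(F)-j_0)>e$, then (I) still holds, because $\varepsilon_E\varepsilon_F$ has order dividing $2e$. So $F\simeq E$ in this situation as well.
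\end{rem}

\subsection{Proofs of the results over $\Q$}\label{sec-final}

\begin{proof}[Proof of Theorem \ref{thB}]
Let $F/\Q$ be congruent to $E$ modulo $p$. By the list of the thirteen rational CM invariants \cite[Appendix A, \S3]{Sil}, the assumption on $E$ leaves two possibilities. Either $j(E)\in\{0,1728\}$, or $E$ has complex multiplication by $\Q(\sqrt{-p})$ with $p\in\{11,19,43,67,163\}$.

\emph{Case 1: $j(E)=j_0$ and $p$ is inert in $K$.} By Theorem \ref{thC}, $E$ and $F$ are isomorphic over $K$. The group $\mathrm{Gal}(K/\Q)$ acts semilinearly on the $K$-line $\mathrm{Hom}_K(E,F)\otimes\Q$, so it fixes a non-zero element. Thus $E$ and $F$ are isogenous over $\Q$.

\emph{Case 2: $j(E)=j_0$ and $p$ splits in $K$.} Over $K$, the module $E[p]$ is the sum of two characters $\psi_1$ and $\psi_2$. On an inertia group above $p$, the character $(\psi_1/\psi_2)^{2e}$ is the $(\pm2e)$-th power of the cyclotomic character, so it is non-trivial. The projective image of $G_{\Q}$ is therefore dihedral of order at least $6$, and its only cyclic subgroup of index two cuts out $K$.

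The curve $F$ gives a non-cuspidal rational point on the modular curve attached to the normalizer of a split Cartan subgroup. For $p\geq11$, all such points are CM points \cite{BPR,B13}. By the previous paragraph, the CM field of $F$ is $K$. After an isogeny over $\Q$ we may assume that $j(F)=j_0$. Then $F_K$ is the twist of $E_K$ by a character $\delta:G_K\to\OO^{\times}$, and $\psi_1\delta\in\{\psi_1,\psi_2\}$. Since $(\psi_1/\psi_2)^{2e}\neq1$, we get $\delta=1$, and we conclude as in Case 1.

\emph{Case 3: $E$ has complex multiplication by $\Q(\sqrt{-p})$.} Let $\varepsilon$ be the quadratic character of this field. The module $E[p]$ is reducible, and its trace vanishes outside the kernel of $\varepsilon$. So its semisimplification has the form $\chi\oplus\chi\varepsilon$.

By the list of the rational points of $X_0(p)$ \cite{Maz}, either $j(F)=j(E)$, or $p=11$ and $j(F)\in\{-11^2,-11\cdot131^3\}$. In the second case, a quadratic twist of $F$ has good reduction at $2$ with $a_2=\pm1$. This is impossible, since $\varepsilon(2)=-1$. So $F$ is the twist of $E$ by a quadratic character $\delta$. Comparing semisimplifications gives $\delta\in\{1,\varepsilon\}$, and in both cases $F$ is isogenous to $E$.
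\end{proof}

\begin{proof}[Proof of Theorem \ref{thA}]
For $p\geq11$, this is a special case of Theorem \ref{thB}.

For $p=7$, Cremona and Freitas \cite[Theorem 1.2]{CF} show that $y^2=x^3+b$ and $y^2=x^3-28/b$ are congruent modulo $7$ for every $b\in\Q^{\times}$. Thus $y^2=x^3-7$ is congruent to $y^2=x^3+4$. The second curve has good reduction at $7$ and the first does not, so they are not isogenous.

For $p\leq5$, the curve $X_E(p)$ has genus zero and a rational point. So the curves congruent to $E$ take infinitely many $j$-invariants, whereas the isogeny class of $E$ is finite.
\end{proof}

\end{document}
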